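\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{lemm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem*{thrmA}{Theorem A}
\newtheorem*{thrmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{ques}[equation]{Question}
\numberwithin{equation}{section}

\newcommand\EG[1]{\mathcal{U}(#1)}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\inv{^{-1}}
\newcommand\pos{\operatorname{pos}}
\newcommand\im{\operatorname{im}}
\newcommand\norm[1]{\Vert#1\Vert}
\newcommand\dive{\preccurlyeq}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[A cubic isoperimetric inequality in affine type]{Garside monoids of cofinite type and a cubic isoperimetric inequality for Artin-Tits groups of affine type}
\author{Claude}
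\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin-Tits group of affine type satisfies a cubic isoperimetric inequality, and that its word problem is solvable in time $O(n^2\log n)$. The method applies to Garside monoids that have infinitely many simple elements, but finitely many relations up to conjugation by the Garside element. We show that the enveloping group of such a monoid is finitely presented, with a Dehn function that is at most cubic, and that this bound is optimal. The result reaches Artin-Tits groups through a Lipschitz retraction defined on the braided crystallographic groups of McCammond and Sulway. It follows that the Dehn function is polynomially bounded for a class of Artin-Tits groups that contains both the type~FC and the affine type.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size of van Kampen diagrams in Artin-Tits groups. For a finite presentation, the \emph{area} of a word that represents~$1$ is the least number of faces in a van Kampen diagram for it, and the \emph{Dehn function}~$\delta(n)$ is the maximal area of such a word of length at most~$n$. For $d \ge 1$, the property $\delta(n) = O(n^d)$ only depends on the group. It is expected that every Artin-Tits group satisfies it with $d = 2$. This is known in spherical type~\cite{Cha}, in type~FC~\cite{HO2}, and in dimension two~\cite{HO1}. The general case cannot follow from an action on a CAT(0) space, as some Artin-Tits groups admit no geometric action of this kind~\cite{OAI}.

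Our starting point is Dehornoy's multifraction reduction~\cite{Deh}. For a noetherian gcd-monoid that satisfies the $3$-Ore condition, it provides van Kampen diagrams of a universal shape, and it solves the word problem under assumptions that include the existence of only finitely many basic elements. An Artin-Tits monoid satisfies the $3$-Ore condition exactly when it is of type~FC, so the irreducible affine types of rank at least three are the first ones to escape. Among them, a quadratic bound is known for $\widetilde A_n$ and~$\widetilde C_n$, which are closely related to mapping class groups~\cite{ChC, Mos}, and for~$\widetilde G_2$, which has dimension two. For the remaining types $\widetilde B_n$, $\widetilde D_n$, $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$, $\widetilde F_4$, we know of no earlier polynomial bound.

Common multiples can be restored by changing the monoid. After Digne~\cite{Di1, Di2}, McCammond and Sulway~\cite{McS} embedded every Artin-Tits group of affine type in the enveloping group of a Garside monoid, and they deduced that the word problem is decidable. The price is that there are infinitely many basic elements. The resulting diagrams have a quadratic number of faces, but the faces are labelled by an infinite family of relations, and they live in a larger group. We overcome these two difficulties. For the first one, we say that a Garside monoid is \emph{of cofinite type} if conjugation by the Garside element has finitely many orbits on the relations $xy = z$ between simple elements.

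\begin{thrmA}
Assume that $M$ is a Garside monoid of cofinite type.

{\rm(i)} The enveloping group~$\EG M$ is finitely presented, and its Dehn function is in~$O(n^3)$. The exponent~$3$ cannot be improved in general.

{\rm(ii)} The word problem for~$\EG M$ is solvable in time $O(n^2 \log n)$.
\end{thrmA}

The proof uses word reversing, as in the case of finitely many simple elements~\cite{Dcp, DeP}. The new point is that a simple element has a position in its orbit, that this position moves by a bounded amount at each step, and that the area of a face is linear in the position. For the second difficulty, we show that the Artin-Tits group is a Lipschitz retract of the larger group. We obtain:

\begin{thrmB}
{\rm(i)} Every Artin-Tits group of affine type has a Dehn function in~$O(n^3)$, and a word problem that is solvable in time $O(n^2 \log n)$.

{\rm(ii)} Let $A$ be a finitely generated Artin-Tits group, and assume that each of its irreducible standard parabolic subgroups with no label~$\infty$ is of spherical or affine type. Then the Dehn function of~$A$ is bounded by a polynomial.
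\end{thrmB}

These results fall short of the expected statement in two respects: the bound is cubic and not quadratic, and we prove nothing for arbitrary Artin-Tits groups. The optimality in Theorem~A shows that a quadratic bound in affine type would require more than the properties of the Garside structure used here.

There are four further sections. Section~\ref{S:Cof} introduces Garside monoids of cofinite type and the position of a simple element. Theorem~A is proved in Section~\ref{S:Rev}. In Section~\ref{S:Retr}, we construct Lipschitz retractions. Section~\ref{S:AT} is devoted to Artin-Tits groups and to the proof of Theorem~B.

\section{Garside monoids of cofinite type}\label{S:Cof}

We recall what we need about Garside monoids, with no finiteness assumption (Subsection~\ref{SS:Gar}). Then we attach an integer to every simple element, and see how it behaves under the lcm operation (Subsection~\ref{SS:Pos}). A general reference is~\cite{Dir}.

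\subsection{Garside monoids}\label{SS:Gar}

As in~\cite{Deh}, a \emph{gcd-monoid} is a cancellative monoid in which $1$ is the only invertible element and any two elements have a left gcd and a right gcd. It is \emph{noetherian} if proper left divisibility and proper right divisibility have no infinite descending chain.

\begin{defi}
A \emph{Garside monoid} is a noetherian gcd-monoid~$M$ together with an element~$\Delta$ whose left divisors coincide with its right divisors and generate~$M$. These divisors are called \emph{simple}. There may be infinitely many of them.
\end{defi}

The following facts are standard~\cite[Chap.\,V]{Dir}. The monoid~$M$ embeds in its enveloping group~$\EG M$. Write $g \dive h$ for $g\inv h \in M$. This is a lattice order on~$\EG M$, invariant under left multiplication, and its join is denoted by~$\vee$. For every~$g$, we have $\Delta^{-N} \dive g$ when $N$ is large. The automorphism
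$$\phi : g \mapsto \Delta\inv g \Delta$$
preserves~$M$, hence the order, and it permutes the simple elements. Left and right divisors of a simple element are simple, and so are the gcds and lcms of simple elements.

\begin{defi}
A \emph{triangle} is a triple $(x, y, z)$ of simple elements, called its \emph{sides}, that satisfies $xy = z$. We say that $M$ is \emph{of cofinite type} if $\phi$ has finitely many orbits on triangles.
\end{defi}

\begin{exam}\label{X:Free}
Let $M$ be generated by elements~$r_n$, $n \in \ZZ$, with the relations saying that $r_n r_{n+1}$ does not depend on~$n$. Call this product~$\Delta$. Then $M$ is a Garside monoid whose simple elements are $1$, $\Delta$, and the~$r_n$, and $\EG M$ is free of rank two~\cite{Bes}. We have $\phi(r_n) = r_{n+2}$. The triangles are $(1, x, x)$, $(x, 1, x)$ and $(r_n, r_{n+1}, \Delta)$, so $M$ is of cofinite type.
\end{exam}

\subsection{The position of a simple element}\label{SS:Pos}

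From now on, $M$ is of cofinite type. Every simple element is a side of a triangle, so $\phi$ has finitely many orbits on simple elements. Call a simple element \emph{periodic} if its orbit is finite. There are finitely many periodic elements, and $1$ and~$\Delta$ are among them. We fix $p \ge 1$ such that $\phi^p$ fixes them all.

\begin{lemm}\label{L:Per}
If two sides of a triangle are periodic, so is the third one. The right lcm and the left gcd of two periodic elements are periodic.
\end{lemm}

\begin{proof}
The elements fixed by~$\phi^p$ form a subgroup of~$\EG M$. They also form a sublattice, because $\phi^p$ is an automorphism of the order.
\end{proof}

Choose one representative in every infinite orbit. A simple element~$x$ that is not periodic is $\phi^n(x_0)$ for a unique representative~$x_0$ and a unique~$n$ in~$\ZZ$. We call $n$ the \emph{position} of~$x$, written $\pos(x)$. We put $\norm x = \vert\pos(x)\vert$ in this case, and $\norm x = 0$ for $x$ periodic. For each~$r$, only finitely many simple elements have norm at most~$r$.

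The difference between the positions of two non-periodic sides of a triangle only depends on the orbit of the triangle. Hence there exists $K \ge 1$ satisfying
\begin{equation}\label{E:K}
\vert \pos(u) - \pos(v) \vert \le K \quad\text{for all non-periodic sides $u, v$ of one triangle.}
\end{equation}

\begin{lemm}\label{L:Drift}
Assume that $x, y$ are simple with norm at most~$r$, and write $x \vee y = xx' = yy'$. Then we have $\norm{x \vee y} \le r + K$, and $x'$ and~$y'$ have norm at most $r + 2K$.
\end{lemm}

\begin{proof}
Put $z = x \vee y$. If $z$ is not periodic, then, by Lemma~\ref{L:Per}, one of $x, y$ is not periodic. It is a side of a triangle that contains~$z$, so \eqref{E:K} gives $\norm z \le r + K$. Next, if $x'$ is not periodic, then another side of the triangle $(x, x', z)$ is not periodic, again by Lemma~\ref{L:Per}, and \eqref{E:K} gives $\norm{x'} \le r + 2K$. The argument for~$y'$ is the same.
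\end{proof}

The point is that the bound involves the maximum of the two norms, and not their sum.

\section{Reversing and van Kampen diagrams}\label{S:Rev}

We first follow the norms along a reversing sequence (Subsection~\ref{SS:Grid}). The cubic bound and the algorithm are deduced in Subsections~\ref{SS:Area} and~\ref{SS:WP}. In Subsection~\ref{SS:Opt}, we show that the bound can be reached.

\subsection{The reversing grid}\label{SS:Grid}

A \emph{signed word} is a finite sequence of letters $x$ or~$x\inv$ with $x$ simple. The letters $1$ and~$1\inv$ are allowed, and they are never erased. A \emph{reversing step} replaces a factor $x\inv y$ with $x' y'^{-1}$, where $x \vee y = xx' = yy'$. It does not change the length of the word or the element it represents. We say that it \emph{uses} the triangles $(x, x', x \vee y)$ and $(y, y', x \vee y)$.

\begin{lemm}\label{L:Grid}
Let $w$ be a signed word of length~$n$ whose letters have norm at most~$r$. After at most $n^2/4$ reversing steps, $w$ is transformed into a word $PQ\inv$ with $P$ and~$Q$ positive. All letters that occur, and all sides of the triangles used, have norm at most $r + 2Kn$.
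\end{lemm}

\begin{proof}
Number the negative letters of~$w$ from right to left, and its positive letters from left to right, both starting from~$1$. View a reversing step as a crossing, in which the $i$th negative letter and the $j$th positive letter exchange their places and receive new labels. Each pair $(i, j)$ crosses at most once. This bounds the number of steps, and the process stops only when all positive letters are on the left.

Before the crossing~$(i, j)$, the last crossing of the $i$th negative letter, if any, was $(i, j-1)$, and that of the $j$th positive letter, if any, was $(i-1, j)$. By Lemma~\ref{L:Drift} and induction on $i + j$, the sides of the two triangles used at~$(i, j)$ have norm at most $r + 2K(i + j - 1)$. Finally, we have $i + j \le n$.
\end{proof}

Starting from~$w$, we reverse it into~$PQ\inv$, and then we reverse $Q\inv P$ into a word $P'Q'^{-1}$ with $P', Q'$ positive. We call this the \emph{double reversing} of~$w$. The next criterion is classical~\cite{Dcp}.

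\begin{lemm}\label{L:Double}
A signed word represents~$1$ in~$\EG M$ if and only if its double reversing ends with a word in which every letter is $1$ or~$1\inv$.
\end{lemm}

\begin{proof}
The final word represents a conjugate of the initial one, so the condition is sufficient. Conversely, if $w$ represents~$1$, then $P$ and~$Q$ represent the same element~$a$ of~$M$. By the formula for an iterated lcm~\cite[Sec.\,2.2]{Deh}, both $QP'$ and~$PQ'$ represent the right lcm of the elements represented by $Q$ and~$P$, which is~$a$. So $P'$ and~$Q'$ represent~$1$. As $M$ has no nontrivial invertible element, all their letters are trivial.
\end{proof}

\subsection{The isoperimetric inequality}\label{SS:Area}

Let $\Sigma$ be the finite set of simple elements of norm~$0$. It consists of the periodic elements and of the chosen representatives. For $x$ simple, define a word~$\omega(x)$ in~$\Sigma^{\pm1}$ by
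$$\omega(x) = x \ \text{ for $x$ periodic}, \qquad \omega(\phi^n(x_0)) = \Delta^{-n} x_0 \Delta^n \ \text{ for $x_0$ a representative}.$$
It represents~$x$, so $\Sigma$ generates~$\EG M$. We extend~$\omega$ to signed words letter by letter. Let $\mathcal R$ be the following finite list of relations, all valid in~$\EG M$:
\begin{gather}
\label{E:R1}
x\Delta = \Delta\,\phi(x) \quad\text{for $x$ periodic},\\
\label{E:R2}
\omega(x)\,\omega(y) = \omega(z) \quad\text{for $(x, y, z)$ a triangle with sides of norm at most~$K$}.
\end{gather}
Areas are counted with respect to~$\mathcal R$. The triangle $(1, 1, 1)$ shows that the letter~$1$ has area at most one.

\begin{lemm}\label{L:Triangle}
If the sides of a triangle $(x, y, z)$ have norm at most~$r$, then the word $\omega(x)\omega(y)\omega(z)\inv$ has area at most $r + 1$.
\end{lemm}

\begin{proof}
If all sides are periodic, this is a relation~\eqref{E:R2}. Otherwise, at most one side is periodic, by Lemma~\ref{L:Per}. Let $n$ be the position of a non-periodic side, so that $\vert n\vert \le r$. By~\eqref{E:K}, the image of the triangle under~$\phi^{-n}$ has sides of norm at most~$K$, so it gives a relation~\eqref{E:R2}.

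For each side~$u$, compare the words $\omega(u)$ and $\Delta^{-n}\,\omega(\phi^{-n}(u))\,\Delta^n$. They are freely equal if $u$ is not periodic. If $u$ is periodic, we pass from one to the other by applying $\vert n\vert$ relations~\eqref{E:R1}. So, after at most $r$ relations, our word becomes a conjugate of a relator.
\end{proof}

\begin{prop}\label{P:Cubic}
The group~$\EG M$ admits the presentation $\langle \Sigma \mid \mathcal R\rangle$, and the associated Dehn function satisfies $\delta(n) \le n^2(4Kn + 1) + n$.
\end{prop}

\begin{proof}
Let $w$ be a word of length~$n$ in~$\Sigma^{\pm1}$ that represents~$1$. It is a signed word with letters of norm~$0$, and we have $\omega(w) = w$. By Lemma~\ref{L:Grid}, applied twice, the double reversing of~$w$ has at most $n^2/2$ steps. So it uses at most $n^2$ triangles, whose sides have norm at most~$4Kn$.

Apply~$\omega$ to all words in this sequence. By Lemma~\ref{L:Triangle}, each triangle costs at most $4Kn + 1$ relations. Passing from $\omega(PQ\inv)$ to~$\omega(Q\inv P)$ is a cyclic permutation, which does not change the area. By Lemma~\ref{L:Double}, the final word consists of $n$ letters~$1^{\pm1}$, so its area is at most~$n$. Hence $w$ is a consequence of~$\mathcal R$, with the stated bound.
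\end{proof}

\subsection{The word problem}\label{SS:WP}

We encode a non-periodic simple element by its representative and its position, written in binary. Periodic elements have constant size.

\begin{prop}\label{P:WP}
The word problem for~$\EG M$ is solvable in time $O(n^2 \log n)$.
\end{prop}

\begin{proof}
We claim that a reversing step on letters of norm at most~$r$ can be computed in time~$O(\log(r+2))$, using a finite table. Call a pair $(x, y)$ of simple elements \emph{close} if one of $x, y$ is periodic, or if their positions differ by at most~$2K$. Close pairs form finitely many orbits under~$\phi^p$. We store the lcm and the two complements for one pair in each orbit. For an arbitrary close pair, we shift the positions by a multiple of~$p$, read the table, and shift back.

Assume that $(x, y)$ is not close. By~\eqref{E:K}, the element $z = x \vee y$ is periodic. By Lemma~\ref{L:Per}, the finitely many periodic right multiples of~$x$, which include~$\Delta$, have a least element~$\widehat x$. It only depends on the orbit of~$x$ under~$\phi^p$, so it can be stored too. As $z$ is periodic, we have $z = \widehat x \vee \widehat y$. The complements $x\inv z$ and~$y\inv z$ are then obtained from the close pairs $(x, z)$ and~$(y, z)$. This proves the claim.

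By Lemma~\ref{L:Double}, it suffices to perform the double reversing of the given word. This can be done in $O(n)$ passes through a word of length~$n$, and all norms are in~$O(n)$ by Lemma~\ref{L:Grid}.
\end{proof}

\subsection{Optimality}\label{SS:Opt}

To complete the proof of Theorem~A, we need an example. The group we use is a double of a free-by-cyclic group, of the kind studied by Bridson~\cite{Bri}.

\begin{prop}\label{P:Opt}
There exists a Garside monoid~$M$ of cofinite type such that the Dehn function of~$\EG M$ is not in~$o(n^3)$.
\end{prop}

\begin{proof}
Let $M_1$ be defined as in Example~\ref{X:Free}, but with two families $r_n$ and~$s_n$ that satisfy $r_n r_{n+1} = s_n s_{n+1} = \Delta_1$ for all~$n$. The elements $1, r_n, s_n, \Delta_1$ form a lattice of height two, and $M_1$ is a Garside monoid of which they are the simple elements~\cite[Chap.\,VI]{Dir}. It is of cofinite type, and $\EG{M_1}$ is the free group~$L$ based on $\Delta_1$, $r = r_0$ and $s = s_0$. Let $\alpha$ be the automorphism of~$M_1$ that maps $r_n$ to~$r_{n+2}$ and fixes every~$s_n$. It fixes $\Delta_1$ and~$s$, and maps $r$ to $\Delta_1\inv r \Delta_1$.

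Let $M_2 = \langle a, b, c \mid abc = bca = cab\rangle^+$. This is a Garside monoid with finitely many simple elements~\cite{DeP}. Its Garside element $\Delta_2 = abc$ is central, and $\EG{M_2}$ is the direct product of $\langle \Delta_2\rangle$ and of the free group based on~$a, b$. Let $a$ and~$b$ act on~$M_1$ by~$\alpha$, let $c$ act by~$\alpha^{-2}$, and put $M = M_1 \rtimes M_2$.

Write the elements of~$M$ as $xy$ with $x \in M_1$ and $y \in M_2$. Left divisibility is then the product of the two left divisibility orders. The same holds on the right if we write them as~$yx$. As $\alpha$ permutes the simple elements of~$M_1$, it follows that $M$ is a Garside monoid for $\Delta = \Delta_1\Delta_2$. A triangle of~$M$ amounts to a triangle of~$M_1$ and a triangle of~$M_2$, and $\phi$ acts on the former by conjugation by~$\Delta_1$ and fixes the latter. So $M$ is of cofinite type.

We have $\EG M = G \times \langle\Delta_2\rangle$, where $G$ is presented by the relations $axa\inv = \alpha(x)$ and $bxb\inv = \alpha(x)$ for $x$ in $\{\Delta_1, r, s\}$. As $G$ is a retract of~$\EG M$, it is enough to bound its Dehn function from below. Put $v = a^n b^{-n}$ and $u = (rs)^n$. As $v$ centralizes~$L$, the word $vuv\inv u\inv$, of length~$8n$, represents~$1$. Consider a van Kampen diagram for it, and project it to the Cayley tree of the free group $G/L$. For $1 \le j \le n$, exactly two edges of the boundary lie over the edge from $a^{j-1}$ to~$a^j$. Hence they are joined by a corridor of faces, all lying over this edge. One side of the corridor goes from $a^j$ to~$ua^j$, so it spells a word in $\Delta_1, r, s$ that represents
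$$\alpha^{-j}(u) = (\Delta_1^j\, r\, \Delta_1^{-j}\, s)^n.$$
This element of~$L$ has length $(2j+2)n$, and each face contributes at most three letters. The $n$ corridors have no face in common, so the area is at least~$n^3/3$.
\end{proof}

\section{Lipschitz retractions}\label{S:Retr}

A subgroup need not inherit an isoperimetric inequality. It does when it is a Lipschitz retract, and Subsection~\ref{SS:Retr} gives a way to recognize this in an amalgamated product. The required ingredient is a projection supplied by the Garside structure (Subsection~\ref{SS:Proj}).

\subsection{Retracts and amalgamated products}\label{SS:Retr}

\begin{defi}
Let $H$ be a subgroup of~$G$. A \emph{Lipschitz retraction} is a map $\rho : G \to H$ that is the identity on~$H$ and such that, for every~$s$ in~$G$, the set $\{\rho(g)\inv \rho(gs) \mid g \in G\}$ is finite. It is \emph{equivariant} if $\rho(hg) = h\rho(g)$ holds for all $h$ in~$H$ and $g$ in~$G$.
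\end{defi}

It suffices to check the finiteness condition for $s$ in a generating set. For $H' \subseteq H \subseteq G$, the composite of Lipschitz retractions $G \to H$ and $H \to H'$ is a Lipschitz retraction, and it is equivariant if both maps are. The next observation is well known; compare~\cite{Alo}.

\begin{lemm}\label{L:Retr}
Assume that $G$ and its subgroup~$H$ are finitely presented, and that there exists a Lipschitz retraction $\rho: G \to H$. If the Dehn function of~$G$ is in~$O(n^d)$, with $d \ge 1$, so is that of~$H$.
\end{lemm}

\begin{proof}
Choose a finite presentation of~$G$ whose generators include those of~$H$. Take a word in the generators of~$H$ that represents~$1$, and a van Kampen diagram for it over~$G$, based at~$1$. Replace every edge, from~$g$ to~$gs$ say, with a path that spells a word for $\rho(g)\inv\rho(gs)$ in the generators of~$H$. These words can be taken from a fixed finite list. The boundary edges can be left unchanged, as their ends lie in~$H$. Each face becomes a loop of bounded length, which has bounded area in~$H$.
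\end{proof}

\begin{lemm}\label{L:Amalg}
Assume $G = A *_D F$. If there exists an equivariant Lipschitz retraction $\sigma : G \to D$, then there exists a Lipschitz retraction $G \to A$.
\end{lemm}

\begin{proof}
By the normal form theorem for amalgamated products, every~$g$ in~$G$ can be written as $g = ag'$, where $a$ lies in~$A$, and $g'$ either lies in~$D$ or has a reduced decomposition that begins with an element of $F \setminus D$. The coset~$aD$ is determined by~$g$. As $\sigma$ is equivariant, the element $\rho(g) = a\,\sigma(g')$ only depends on~$g$. For $g$ in~$A$, we can take $a = g$, whence $\rho(g) = g$.

Let $s$ lie in~$A$ or in~$F$. If $g$ and~$s$ both lie in~$A$, we have $\rho(g)\inv\rho(gs) = s$. In all other cases, the element~$g's$ is again in~$D$ or has a reduced decomposition beginning in $F \setminus D$. So the same~$a$ can be used for $g$ and for~$gs$, and we find $\rho(g)\inv\rho(gs) = \sigma(g')\inv\sigma(g's)$. This lies in a finite set that only depends on~$s$.
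\end{proof}

\subsection{Projecting to the periodic subgroup}\label{SS:Proj}

We return to a Garside monoid~$M$ of cofinite type. The map below is an analogue of the largest prefix lying in a parabolic submonoid; see~\cite{God} for subgroups of this kind in finite type.

\begin{prop}\label{P:Proj}
Let $F$ be the subgroup of~$\EG M$ generated by the periodic simple elements. Then there exists an equivariant Lipschitz retraction $\EG M \to F$.
\end{prop}

\begin{proof}
First, $F$ is the subgroup fixed by~$\phi^p$. Indeed, let $g$ be fixed by~$\phi^p$. After multiplying it by a power of~$\Delta$, we may assume $g \in M$. If $g \ne 1$, the left gcd~$x$ of $g$ and~$\Delta$ is a nontrivial simple element. It is fixed by~$\phi^p$, and so is $x\inv g$. We conclude by noetherian induction. In particular, $F$ is closed under~$\vee$.

For $g$ in~$\EG M$, consider the set of all~$f$ in~$F$ that satisfy $f \dive g$. It contains $\Delta^{-N}$ for large~$N$. It has a maximal element, because an increasing sequence of such elements~$f$ gives a sequence of elements~$f\inv g$ of~$M$ that decreases for right divisibility. As the set is closed under~$\vee$, it has a greatest element, which we call~$\pi(g)$.

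The map~$\pi$ preserves the order and is the identity on~$F$. Left multiplication by an element~$f$ of~$F$, and right multiplication by~$\Delta$, are automorphisms of the order that preserve~$F$. Hence we have $\pi(fg) = f\pi(g)$ and $\pi(g\Delta) = \pi(g)\Delta$. If $s$ is simple, then $g \dive gs \dive g\Delta$ implies
$$\pi(g) \dive \pi(gs) \dive \pi(g)\Delta.$$
So $\pi(g)\inv\pi(gs)$ is a simple element that lies in~$F$. It is therefore one of the finitely many periodic elements.
\end{proof}

\section{The case of Artin-Tits groups}\label{S:AT}

We state the results of McCammond and Sulway in Subsection~\ref{SS:McS}, and check in Subsection~\ref{SS:AffCof} that their monoid is of cofinite type. The two parts of Theorem~B are proved in Subsections~\ref{SS:Aff} and~\ref{SS:Inf}.

\subsection{The crystallographic monoid}\label{SS:McS}

Let $W$ be an irreducible affine Coxeter group, acting on a Euclidean space of dimension~$d$, and let $A$ be the associated Artin-Tits group. Let $w$ be a Coxeter element of~$W$, that is, a product of the $d+1$ simple reflections. We write $\ell$ for the length with respect to the set of all reflections of~$W$, and we put
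$$P_W = \{u \in W \mid \ell(u) + \ell(u\inv w) = \ell(w)\}.$$
An isometry is \emph{elliptic} if it has a fixed point, and its linear part is denoted with a bar. It is known~\cite{McC} that $\ell(w) = d + 1$, that $w$ is not elliptic, and that the vectors fixed by~$\bar w$ form a line. Taking the origin on the axis of~$w$, we can therefore write $w(\xi) = \bar w\xi + c$, where $c$ is a nonzero vector that spans this line. If $\bar w^p = 1$, then $w^p$ is the translation by~$pc$.

The following statement collects Theorems A, B, C and the results of Sections 6--9 of~\cite{McS}. They are reviewed in~\cite[Sec.\,2 and~6]{PaS}.

\begin{thrm}[McCammond--Sulway]\label{T:McS}
There exists a Garside monoid~$M$ whose simple elements form a set of isometries $P = P_W \cup P_F$, such that $\Delta$ is~$w$ and $\phi$ acts on~$P$ as conjugation by~$w$, with the following properties.

{\rm(i)} The set~$P_F$ is finite and stable under~$\phi$. If $u$ lies in $P \setminus P_F$, then both $u$ and~$u\inv w$ are elliptic, and the left divisors of~$u$ in~$M$ are the elements~$u'$ of~$W$ that satisfy $\ell(u') + \ell(u'^{-1}u) = \ell(u)$.

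{\rm(ii)} The subgroup of~$\EG M$ generated by~$P_W$ is isomorphic to~$A$. Either it is the whole of~$\EG M$, or we have $\EG M = A *_D F$, where $F$ is the subgroup generated by~$P_F$.

{\rm(iii)} In the latter case, $F$ is a direct product $F_1 \times \dots \times F_k$ of Artin-Tits groups of spherical type~$B$. There are surjective homomorphisms $\chi_i : F_i \to \ZZ$, the winding numbers, such that $\chi_i$ is nonzero on the center of~$F_i$, and $D$ is the subgroup of~$F$ defined by $\chi_1 = \dots = \chi_k$.
\end{thrm}

In the terminology of~\cite{McS}, $P_F$ is the interval of the factorable group, and $P \setminus P_F$ is the middle row of the interval~$P_W$.

\subsection{Cofiniteness}\label{SS:AffCof}

Conjugation by~$w$ was used by Paolini and Salvetti~\cite{PaS} to reduce a classifying space to a finite complex. The finiteness statement we need has a short direct proof.

\begin{prop}\label{P:AffCof}
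The monoid~$M$ of Theorem~\ref{T:McS} is of cofinite type, and its periodic simple elements are the elements of~$P_F$.
\end{prop}

\begin{proof}
Choose~$p$ so that $\bar w^p = 1$ and $\phi^p$ fixes the finite set~$P_F$ pointwise. Let $u$ lie in $P \setminus P_F$, and put $v = u\inv w$. Write $u(\xi) = \bar u\xi + a$ and $v(\xi) = \bar v\xi + b$. As $u$ and~$v$ are elliptic and $uv = w$, we have
\begin{equation}\label{E:Lin}
a \in \im(\bar u - 1), \qquad b \in \im(\bar v - 1), \qquad a + \bar u b = c.
\end{equation}
There are finitely many possibilities for~$\bar u$, and $\bar u$ determines~$\bar v$. We fix them, and study the solutions of~\eqref{E:Lin}.

The image of the linear map $(a, b) \mapsto a + \bar u b$, defined on $\im(\bar u - 1) \oplus \im(\bar v - 1)$, is the sum of these two spaces. It contains~$c$. It also contains $\im(\bar w - 1)$, which is the hyperplane orthogonal to~$c$, because of $\bar w - 1 = (\bar u - 1)\bar v + (\bar v - 1)$. So the map is onto. It follows that $\bar u$ does not fix~$c$: otherwise $\bar v$ would fix it too, and both spaces would be orthogonal to~$c$.

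Conjugation by the translation~$w^p$ preserves $\bar u$ and~$\bar v$, and it changes~$a$ by the nonzero vector $\pm p(\bar u - 1)c$. So $u$ is not periodic, and \eqref{E:Lin} has more than one solution. On the other hand, we have
$$\dim \im(\bar u - 1) + \dim \im(\bar v - 1) \le \ell(u) + \ell(v) = d + 1.$$
Hence equality holds, and the solutions of~\eqref{E:Lin} form a line, on which $\phi^p$ acts by a nontrivial translation. As $W$ is discrete, the solutions that come from elements of~$W$ form finitely many orbits. Thus $\phi^p$ has finitely many orbits on~$P$.

We also obtained $\dim\im(\bar u - 1) = \ell(u)$. So, in every decomposition of~$u$ as a product of $\ell(u)$ reflections, the mirrors have independent normal vectors. Their intersection has codimension~$\ell(u)$ and is fixed by~$u$, hence it is the whole fixed set of~$u$. By Theorem~\ref{T:McS}(i), all left divisors of~$u$ therefore lie in the stabilizer of one point in~$W$, and there are finitely many of them.

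Finally, a triangle $(x, y, z)$ is determined by $x$ and~$z$. If $z$ lies in~$P_F$, there are finitely many choices for~$z$, each fixed by~$\phi^p$, and finitely many orbits for~$x$. Otherwise, there are finitely many orbits for~$z$ and, for each~$z$, finitely many choices for~$x$.
\end{proof}

\subsection{The affine type}\label{SS:Aff}

One retraction is still missing.

\begin{lemm}\label{L:Diag}
In the situation of Theorem~\ref{T:McS}{\rm(iii)}, there exists an equivariant Lipschitz retraction $F \to D$.
\end{lemm}

\begin{proof}
View each~$\chi_i$ as a homomorphism on~$F$. For $2 \le i \le k$, choose~$f_i$ in~$F_i$ with $\chi_i(f_i) = 1$, and $z_i$ in the center of~$F_i$ with $e_i = \chi_i(z_i) > 0$. For $g$ in~$F$, write
$$\chi_i(g) - \chi_1(g) = q_i e_i + r_i \quad\text{with } 0 \le r_i < e_i,$$
and put $\tau(g) = g \prod_{i \ge 2} z_i^{-q_i} f_i^{-r_i}$. Then $\tau(g)$ lies in~$D$. The integers $q_i$ and~$r_i$ vanish for $g$ in~$D$, and they do not change when $g$ is multiplied on the left by an element of~$D$. So $\tau$ is the identity on~$D$, and it is equivariant. When $g$ is multiplied on the right by a fixed element~$s$, each~$q_i$ changes by a bounded amount. As the elements~$z_i$ are central and the exponents~$r_i$ are bounded, $\tau(g)\inv\tau(gs)$ takes finitely many values.
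\end{proof}

\begin{proof}[Proof of Theorem~B{\rm(i)}]
Assume first that $A$ is irreducible, and let $M$ be as in Theorem~\ref{T:McS}. By Prop.\,\ref{P:AffCof}, it is eligible for Theorem~A. As $A$ is a finitely generated subgroup of~$\EG M$, its word problem is solvable in time $O(n^2\log n)$.

If $A = \EG M$, the bound on the Dehn function follows directly. Otherwise, we have $\EG M = A *_D F$, and, by Prop.\,\ref{P:AffCof}, $F$ is the subgroup generated by the periodic simple elements. Composing the maps of Prop.\,\ref{P:Proj} and Lemma~\ref{L:Diag} gives an equivariant Lipschitz retraction $\EG M \to D$. Lemma~\ref{L:Amalg} then gives a Lipschitz retraction $\EG M \to A$. By Lemma~\ref{L:Retr}, the Dehn function of~$A$ is in~$O(n^3)$.

In general, $A$ is a direct product of irreducible groups. Sorting the letters of a word according to the factors requires at most $n^2$ commutation relations, so both bounds remain valid.
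\end{proof}

\subsection{Infinite labels}\label{SS:Inf}

Let $A$ be an Artin-Tits group with a finite standard generating set~$S$. For $I \subseteq S$, let $A_I$ be the subgroup generated by~$I$. We use two known results. By~\cite{vdL}, $A_I$ is the Artin-Tits group defined by the relations that involve only~$I$. By~\cite{ChP}, an element of~$A_I$ that is represented by a word of length~$n$ in~$S^{\pm1}$ is represented by a word of length at most~$n$ in~$I^{\pm1}$.

\begin{prop}\label{P:Inf}
Assume that, for some $e \ge 2$, every irreducible subgroup~$A_I$ with no label~$\infty$ has a Dehn function in~$O(n^e)$. Then the Dehn function of~$A$ is in $O(n^{e + \vert S\vert})$.
\end{prop}

\begin{proof}
We use induction on~$\vert S\vert$. If no label is infinite, then $A$ is a direct product of groups covered by the assumption, and we conclude as above. Otherwise, let $s, t$ be connected by the label~$\infty$. Then $A$ is the amalgamated product of $A_{S \setminus \{s\}}$ and $A_{S \setminus \{t\}}$ over $A_{S \setminus \{s, t\}}$.

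Let $u$ be a word of length at most~$n$ that represents~$1$. If $u$ does not involve both $s$ and~$t$, the induction hypothesis applies to it. Otherwise, write $u = u_1 \cdots u_m$ with $m \ge 2$, where the factors alternately involve $s$ but not~$t$, and $t$ but not~$s$. By the normal form theorem, some~$u_i$ represents an element of~$A_{S \setminus\{s, t\}}$. Replace~$u_i$ with an equivalent word in $(S \setminus \{s, t\})^{\pm1}$ that is not longer. By induction hypothesis, this costs $O(n^{e + \vert S\vert - 1})$ relations. The length of~$u$ does not increase, and the number of letters $s^{\pm1}$ and~$t^{\pm1}$ decreases. So at most $n$ such steps are needed.
\end{proof}

Artin-Tits groups of spherical type have a Dehn function in~$O(n^2)$, by~\cite{Cha}. Hence Theorem~B(ii) follows from Theorem~B(i) and Prop.\,\ref{P:Inf}. Using the quadratic bound of~\cite{HO1} as well, we obtain a slightly more general statement.

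\begin{coro}
If every irreducible standard parabolic subgroup of~$A$ with no label~$\infty$ is of spherical type, of affine type, or of dimension two, then the Dehn function of~$A$ is bounded by a polynomial.
\end{coro}

In the example of Prop.\,\ref{P:Opt}, the cubic lower bound arises because every path from $1$ to~$a^nb^{-n}$ has to shift the family~$(r_n)$ far away from the family~$(s_n)$ before shifting it back. We do not know how to exclude a similar behavior in the crystallographic monoids.

\begin{ques}
{\rm(i)} Is the Dehn function of the group~$\EG M$ of Theorem~\ref{T:McS} quadratic? By Lemma~\ref{L:Retr}, a positive answer would give a quadratic bound for all Artin-Tits groups of affine type.

{\rm(ii)} Is the Dehn function of every Artin-Tits group bounded by a polynomial? By Prop.\,\ref{P:Inf}, it is enough to consider irreducible groups with no label~$\infty$.
\end{ques}

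\end{document}
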